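# Hardness of Quantum Distributed Subgraph Detection and Coloring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the near-quadratic lower bounds of the CONGEST model survive when messages are quantum. The classical proofs reduce from set disjointness, which yields only near-linear quantum bounds.

We show that for every large constant $k$, detecting some fixed graph with at most $k$ vertices takes $n^{2-O(k^{-1/5})}$ quantum rounds, even in networks of diameter 3. Detecting a $k$-clique in a graph split between two parties takes $n^{2-O(k^{-1/5})}$ qubits. We also prove nearly tight bounds of $\tilde\Omega(n^2)$ quantum rounds for 3-colorability, maximum independent set, minimum dominating set and Hamiltonian path.

The proofs combine lower bound graphs based on bit-gadgets with a new function that has short witnesses and large approximate degree. This function also gives DNF formulas of polylogarithmic width and *linear* approximate degree. Consequently, an $N$-bit function can have polylogarithmic nondeterministic communication complexity and quantum communication complexity $\Omega(N)$.

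## 1 Introduction

In the CONGEST model, the $n$ vertices of a network exchange $O(\log n)$-bit messages over its edges in synchronous rounds. Collecting the entire graph takes $O(n^2)$ rounds, and for several basic problems little more can be done. Censor-Hillel, Khoury and Paz [CKP17] proved this for 3-colorability and vertex cover. Bachrach et al. [BCD+19] proved it for dominating set, Hamiltonian path and other optimization problems. Even detecting a fixed $k$-vertex subgraph takes $n^{2-\Theta(1/k)}$ rounds for the worst pattern [FGKO18, EFF+19].

Much less is known when messages consist of qubits. The $\tilde\Omega(\sqrt n)$ bounds for global problems persist [EKNP14], while diameter computation and clique detection admit quantum speedups [LM18, CFL+22]. The near-quadratic bounds above all embed set disjointness on about $n^2$ bits, whose quantum complexity is only about $n$ [Raz03, AA05]. To our knowledge, no superlinear quantum round lower bound was known for any of these problems.

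The same gap appears with two parties. Triangle detection costs $\Theta(n)$ qubits [IKL+12], and we know of no earlier superlinear bound for any fixed subgraph. Such bounds were recently obtained for quantum *queries*: $n^{2-O(1/\sqrt k)}$ for $k$-cliques [GZ26] and $\Omega(n^{13/12})$ for triangles [CGZ26]. Their methods are not known to apply to communication, where each player sees a whole input for free.

Could quantum messages, then, solve all of these problems in nearly linear time? We show that they cannot.

### 1.1 Contributions, obstacles and techniques

**Lower bounds for fixed subgraphs.** We start from the design of [BCD+19], which builds on [ACK16, CKP17]. Each player stores an input matrix as the edges between two *rows* of vertices. A *bit-gadget* with a tiny cut forces both players to select the same entry. Grover search over the entries defeats this construction.

We make the gadget synchronize many entries, and let the graph check a relation among their addresses. As with the code gadget of [BCD+19], and as in [FGKO18], addresses are written over a larger alphabet. Splitting arithmetic constraints into digits is an idea from [ALW14].

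- Two-party detection of $K_k$ requires $n^{2-O(k^{-1/5})}$ qubits. Some pattern with at most $k$ vertices requires that many quantum rounds (Theorem 3.1).

**Lower bounds for NP-hard problems.** A second lesson of [BCD+19] is that a sequential reduction is useful only if it keeps the cut small and spends no vertex on an input edge. We follow this rule, and synchronize polylogarithmically many entries.

- 3-colorability, maximum independent set, minimum vertex cover, minimum dominating set and Hamiltonian path take $\tilde\Theta(n^2)$ quantum rounds (Theorem 4.1).

**A replacement for set disjointness.** The main obstacle is to find a hard function whose witnesses a small graph can check. The closest earlier results concern approximate degree. For every constant $\delta>0$, Bun and Thaler [BT17] obtained approximate degree $\Omega(N^{1-\delta})$ for $\mathrm{AC}^0$ circuits and for DNF formulas of polylogarithmic width. Sherstov [She22] obtained it with constant width. However, a general DNF on $n^2$ variables has too many terms to wire into an $n$-vertex graph, and a loss of $N^\delta$ is too large for Theorem 4.1.

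We give a direct construction whose witnesses are defined by linear equations. Repeatedly re-encoding the input as a list is the strategy of [BT17, BKT18, She22], and the link between approximate degree and secret sharing is from [BIVW16]. Our step splits each symbol into two shares, and its analysis needs just one inequality for univariate polynomials. It loses only a constant factor, so it can be iterated until the degree is linear.

- There are DNF formulas of width $O(\log^5N)$ and approximate degree $\Omega(N)$ (Theorem 2.2).

**Limitations.** We do not determine the exact dependence of the exponent on $k$. Also, Theorem 2.2 gives constant-depth circuits of linear approximate degree only at quasipolynomial size. The case of polynomial size remains open.

### 1.2 Preliminaries

We write $[m]=\{0,\dots,m-1\}$. In the quantum CONGEST model, each edge carries $O(\log n)$ qubits per round. Vertices may share input-independent entanglement, and the error probability is at most $1/3$. The answer to a decision problem may be the AND or the OR of the output bits. Complexities are worst-case over graphs with at most $n$ vertices.

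For a finite alphabet $\Sigma$, a function $P:\Sigma^M\to\mathbb R$ has *degree at most $D$* if it is a sum of functions that each depend on at most $D$ coordinates. The *approximate degree* $\widetilde{\deg}(F)$ is the least degree of a function within $1/3$ of $F$ everywhere. For $\Sigma=\{0,1\}$ these are the usual notions.

We use two classical facts about a real polynomial $h$ of degree at most $D$.

- *Markov:* if $|h|\le B$ on $[0,1]$, then $|h'(0)|\le 2BD^2$.
- *Bernstein:* if $|h|\le B$ on $[-1,1]$, then for every complex $\zeta$ we have $|h(\zeta)|\le B\big(|\zeta|+\sqrt{1+|\zeta|^2}\big)^D\le Be^{D|\zeta|}$.

### 1.3 Quantum Communication Complexity

Let $Q^*(g)$ be the number of qubits that Alice and Bob need in order to compute $g(x,y)$ with error $1/3$, given prior entanglement. For $f:\{0,1\}^N\to\{0,1\}$ and $x,y\in\{0,1\}^{N\times4}$, define
$$f^\wedge(x,y)=f(Z),\qquad Z_i=\bigvee_{s\in[4]}(x_{i,s}\wedge y_{i,s}).$$

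**Theorem 1.1 (pattern matrix method [She11]).** *For every $f$, we have $Q^*(f^\wedge)\ge\Omega(\widetilde{\deg}(f))-O(1)$, with absolute constants.*

### 1.4 Families of Lower Bound Graphs

Following [CKP17, BCD+19], connected graphs $G_{x,y}$ on a fixed vertex set $V_A\cup V_B$ form a *family of lower bound graphs* for a function $g$ and a property $\mathcal P$ if:

1. the edges inside $V_A$ depend only on $x$, and those inside $V_B$ only on $y$;
2. the set $E_{cut}$ of edges between $V_A$ and $V_B$ is fixed;
3. $G_{x,y}$ has $\mathcal P$ exactly when $g(x,y)=1$.

**Theorem 1.2.** *Given such a family, deciding $\mathcal P$ takes $\Omega\big((Q^*(g)-2)/(|E_{cut}|\log n)\big)$ quantum rounds.*

*Proof.* Each player simulates one side and forwards the qubits that cross the cut. At the end, each sends one bit summarizing the outputs on that side. ∎

## 2 A Hard Function with Short Witnesses

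Let $\kappa$ be a sufficiently large integer and let $1\le t\le\kappa/10$. Throughout,
$$K=2^\kappa,\quad M=K^2,\quad w=2^t,\quad \epsilon=(3/4)^t,\quad \ell=1+t(2\kappa+1).$$

**The function.** Identify $[M]$ with $\{0,1\}^{2\kappa}$. Let $\Sigma_0=\{0,1\}$ and $\Sigma_j=[M]\times\{0,1\}\times\Sigma_{j-1}$, so that $\Sigma_t=\{0,1\}^\ell$. For $A\subseteq\Sigma_j$, let
$$\mathrm{dec}(A)=\{\sigma\oplus\sigma' : (i,0,\sigma),(i,1,\sigma')\in A\text{ for some }i\}\subseteq\Sigma_{j-1}.$$
For a list $Y\in\Sigma_t^M$, set $F_t(Y)=1$ if and only if $1\in\mathrm{dec}^t(\{Y_p:p\in[M]\})$.

We will also use an equivalent description. Given $(W_1,\dots,W_w)\in\Sigma_t^w$, group consecutive entries into pairs. Check that each pair has the form $(i,0,\sigma),(i,1,\sigma')$, and replace it by $\sigma\oplus\sigma'$. The tuple is *valid* if $t$ such rounds succeed and leave the bit 1. Then $F_t(Y)=1$ exactly when $(Y_{p_1},\dots,Y_{p_w})$ is valid for some positions $p_1,\dots,p_w$, not necessarily distinct.

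These checks never mix different coordinates of $\{0,1\}^\ell$. Validity is therefore a conjunction of $\ell$ conditions, each reading a single coordinate of $W_1,\dots,W_w$. It has a circuit of size $O(w\ell)$.

**Theorem 2.1.** $\widetilde{\deg}(F_t)>2^{-26}K^{2-\epsilon}$.

### 2.1 The lower bound on approximate degree

**Intuition.** Split every symbol of a list into two random shares, and scatter copies of the shares over a longer list. A term of a polynomial learns about a symbol only if it reads both shares. We show that the terms that learn about many symbols have negligible total effect. Otherwise, oversampling the shares of those symbols would make the polynomial unbounded. Thus undoing one encoding step lowers the degree, and undoing all steps gives an impossibly good polynomial for OR.

**The encoding.** Let $M_j=M/32^{t-j}$. For $Y\in\Sigma_{j-1}^{M_{j-1}}$, define the random list $\mathrm{Enc}(Y)\in\Sigma_j^{M_j}$ as follows, with all choices independent.

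1. For each $i\in[M_{j-1}]$, choose a uniform $\sigma_{i,0}\in\Sigma_{j-1}$ and set $\sigma_{i,1}=\sigma_{i,0}\oplus Y_i$.
2. Each position in $[M_j]$ draws a uniform *label* $(i,a)\in[M_{j-1}]\times\{0,1\}$ and receives the entry $(i,a,\sigma_{i,a})$.

**Claim 2.1.** *Let $g$ be a polynomial of degree at most $D$ with a zero of order at least $r\ge1$ at $0$. If $|g|\le B$ on $[0,1]$, then $|g(\xi)|\le B(e^2D^2\xi/r^2)^r$ for all $\xi\in[0,1]$.*

*Proof.* For $\xi>(r/D)^2$ the bound exceeds $B$, so assume $\xi\le(r/D)^2$. The polynomial $h(\zeta)=g(\zeta^2)$ has degree at most $2D$ and is bounded by $B$ on $[-1,1]$. By Bernstein's inequality, $|h|\le Be^{2r}$ on the circle $|\zeta|=r/D$. Apply the maximum principle to the polynomial $h(\zeta)/\zeta^{2r}$, and evaluate at $\zeta=\sqrt\xi$. ∎

**Lemma 2.1.** *Let $m=M_{j-1}$, let $0<D\le m$, and let $d=4D^{4/3}m^{-1/3}$. If $P:\Sigma_j^{M_j}\to[-2,2]$ has degree at most $D$, then $Y\mapsto\mathbb E\,P(\mathrm{Enc}(Y))$ is everywhere within $2^{2-d}$ of a function of degree at most $d$.*

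*Proof.* For $U\subseteq[m]$, define $\mathrm{Enc}_U$ like $\mathrm{Enc}$, except that for $i\notin U$ the two shares are independent and uniform. Let
$$\Delta_S(Y)=\sum_{U\subseteq S}(-1)^{|S\setminus U|}\,\mathbb E\,P(\mathrm{Enc}_U(Y)).$$
This function depends only on the coordinates in $S$. By Möbius inversion, $\sum_{S\subseteq[m]}\Delta_S(Y)=\mathbb E\,P(\mathrm{Enc}(Y))$. It suffices to bound the terms with $|S|>d$.

Fix $Y$ and a set $S$ of size $s\ge1$. For a vector $L$ of labels, let
$$\delta(L)=\sum_{U\subseteq S}(-1)^{|S\setminus U|}\,\mathbb E\big[P(\mathrm{Enc}_U(Y))\mid L\big].$$
Then $|\delta(L)|\le2^{s+1}$. Write $P=\sum_JP_J$, where $P_J$ reads a set $J$ of at most $D$ positions. Correspondingly $\delta=\sum_J\delta_J$, where $\delta_J$ depends only on the labels $L_J$.

Suppose that some label $(i,a)\in S\times\{0,1\}$ is missing from $L_J$. Then $P_J$ sees at most one share of $i$. That share is uniform and independent of the shares of all other indices, whether or not $i\in U$. The terms for $U$ and $U\triangle\{i\}$ therefore cancel. Hence
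$$\delta_J(L)=0\quad\text{unless all }2s\text{ labels of }S\times\{0,1\}\text{ occur in }L_J.\tag{1}$$
In particular, $\Delta_S=0$ when $2s>D$, so we may assume $s<m$.

Now change the distribution of the labels. Each position independently draws a uniform label from $S\times\{0,1\}$ with probability $\xi$, and a uniform label outside this set otherwise. Let $g(\xi)=\mathbb E\,\delta(L)$. Then $|g|\le2^{s+1}$ on $[0,1]$, and $g(s/m)=\Delta_S(Y)$.

A value of $L_J$ with $c$ entries in $S\times\{0,1\}$ has probability proportional to $\xi^c(1-\xi)^{|J|-c}$. By (1), $g$ is a polynomial of degree at most $D$ that is divisible by $\xi^{2s}$. Claim 2.1 gives
$$|\Delta_S(Y)|\le2^{s+1}\Big(\frac{e^2D^2}{4sm}\Big)^{2s}.$$
There are at most $(em/s)^s$ sets of size $s$, so
$$\sum_{|S|=s}|\Delta_S(Y)|\le2\Big(\frac{e^5D^4}{8s^3m}\Big)^s.$$
For $s>d$ we have $s^3m>64D^4$, and the right side is at most $2^{1-s}$. The sum over all $s>d$ is at most $2^{2-d}$. ∎

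Next we check that the encoding preserves the answer. Let $\mathbf e_i\in\{0,1\}^{M_0}$ be the $i$-th unit vector.

**Claim 2.2.** *We always have $F_t(\mathrm{Enc}^t(\mathbf 0))=0$. For every $i$, we have $\Pr[F_t(\mathrm{Enc}^t(\mathbf e_i))=1]\ge0.99$.*

*Proof.* Let $Y^{(j)}$ be the list after $j$ steps, and let $A_j$ be its set of entries. The map $\mathrm{dec}$ is monotone and $\mathrm{dec}(A_j)\subseteq A_{j-1}$. This proves the first statement.

For the second, let $R_t=[M_t]$. Let $R_{j-1}$ consist of the indices both of whose labels are drawn in step $j$ by positions of $R_j$. By downward induction, $Y^{(j)}_p\in\mathrm{dec}^{t-j}(A_t)$ for all $p\in R_j$. So it suffices that $i\in R_0$.

The set $R_j$ depends only on the labels of steps $j+1,\dots,t$, which are independent of the labels of step $j$. Condition on $R_j$, and suppose that $|R_j|\ge M_j/2=16M_{j-1}$. A fixed index then lies outside $R_{j-1}$ with probability at most $2e^{-8}<0.001$.

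Changing one of the at most $32M_{j-1}$ relevant labels changes $|R_{j-1}|$ by at most 1. By McDiarmid's inequality, $|R_{j-1}|\ge M_{j-1}/2$ except with probability $e^{-M_{j-1}/144}$. Since $M_0\ge K^{3/2}$, we get $\Pr[i\notin R_0]\le0.001+te^{-M_0/144}\le0.01$. ∎

**Proof of Theorem 2.1.** Let $D_j=2^{-26}M_jK^{-(3/4)^j}$. Direct substitution gives
$$4D_j^{4/3}M_{j-1}^{-1/3}=D_{j-1},\qquad 2^{-26}\sqrt K\le D_0\le D_j\le M_{j-1}\qquad(1\le j\le t).$$

Suppose that $P_t$ has degree at most $D_t=2^{-26}K^{2-\epsilon}$ and approximates $F_t$. Applying Lemma 2.1 for $j=t,\dots,1$ gives functions $P_{t-1},\dots,P_0$, where $P_j$ has degree at most $D_j$. Averaging does not increase errors, so the accumulated error is at most $t2^{2-D_0}\le0.01$. In particular, each $P_j$ takes values in $[-2,2]$, as the lemma requires.

Thus $P_0(Y)$ is within $0.01$ of $\mathbb E\,P_t(\mathrm{Enc}^t(Y))$ for all $Y\in\{0,1\}^{M_0}$. Claim 2.2 gives $P_0(\mathbf e_i)-P_0(\mathbf 0)\ge0.3$ for every $i$.

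We finish with the standard argument for OR [NS94]. Let $h(\xi)$ be the mean of $P_0$ when each bit is 1 independently with probability $\xi$. This polynomial has degree at most $D_0$ and is bounded by 2 on $[0,1]$. Moreover,
$$h'(0)=\sum_i\big(P_0(\mathbf e_i)-P_0(\mathbf 0)\big)\ge0.3M_0.$$
Markov's inequality gives $h'(0)\le4D_0^2\le2^{-50}M_0$, a contradiction. ∎

### 2.2 The two-party version

Fix $b\ge1$ and cut the $\ell$ coordinates into $r=\lceil\ell/b\rceil$ *digits* of at most $b$ bits. Write $W[c]$ for the $c$-th digit of $W\in\Sigma_t$. Take a variable $Z_{p,c,v}$ for each position $p$, digit $c$ and value $v$ of that digit. Define
$$f_{t,b}(Z)=\bigvee_{p_1,\dots,p_w}\ \bigvee_{(W_1,\dots,W_w)\text{ valid}}\ \bigwedge_{u,c}Z_{p_u,c,W_u[c]},\qquad \mathrm{TREE}_{t,b}=f_{t,b}^\wedge.$$
Substituting the indicator of $Y_p[c]=v$ for $Z_{p,c,v}$ turns $f_{t,b}$ into $F_t$. Hence $\widetilde{\deg}(f_{t,b})\ge\widetilde{\deg}(F_t)$.

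A *witness* is a bit string $z$ that lists positions $p_u$, symbols $W_u$ and values $s_{u,c}\in[4]$. Its length is $w(2\kappa+\ell+2r)$. For each of the $wr$ pairs $q=(u,c)$, define two substrings of $z$:

- $\mathrm{row}_q(z)$ is the first half of $p_u$;
- $\mathrm{col}_q(z)$ consists of the second half of $p_u$, the digit $W_u[c]$, and $s_{u,c}$.

Arrange the bits of $x$ that belong to digit $c$ in a matrix $x^q$, so that
$$x^q[\mathrm{row}_q(z),\mathrm{col}_q(z)]=x_{p_u,c,W_u[c],s_{u,c}}.$$
This matrix has $K$ rows and at most $2^{b+2}K$ columns. We say that $z$ *fits* $x$ if its tuple is valid and all $wr$ of these entries equal 1. Theorems 1.1 and 2.1 give the following.

**Corollary 2.1.** *$\mathrm{TREE}_{t,b}(x,y)=1$ exactly when some witness fits both $x$ and $y$. Moreover, $Q^*(\mathrm{TREE}_{t,b})=\Omega(K^{2-\epsilon})$.*

### 2.3 Linear approximate degree

Let $t^*=\lceil\log_{4/3}\kappa\rceil$. For $t=t^*$ we have
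$$K^\epsilon\le2,\qquad w=O(\kappa^{2.41}),\qquad \ell=O(\kappa\log\kappa).$$

**Theorem 2.2.** *For every large $N$, there is a DNF formula $f$ on $N$ variables with width $O(\log^5N)$ and approximate degree $\Omega(N)$. The function $f^\wedge$ has nondeterministic communication complexity $O(\log^6N)$, and $Q^*(f^\wedge)=\Omega(N)$.*

*Proof.* Take $t=t^*$. The function $F_t$ has $M\ell$ input bits and approximate degree $\Omega(M)$. We recover the factor $\ell$ by coset coding [OW84] with a sparse matrix.

Let $N=100M\ell$. Other values of $N$ are handled by adding dummy variables. Let $A\in\mathbb F_2^{M\ell\times N}$ have independent entries, each equal to 1 with probability $1/M$. For a row vector $v$ of weight $a\ge1$, the coordinates of $vA$ are independent. Each equals 1 with probability
$$\tfrac12\big(1-(1-2/M)^a\big)\ge0.4\min(a/M,1).$$
By the Chernoff bound, the inequality
$$|vA|\ge20\ell\min(|v|,M)\tag{2}$$
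fails with probability at most $e^{-5\ell\min(a,M)}$.

There are at most $(M\ell)^a\le2^{\ell a}$ vectors of weight $a$, and $2^{\ell M}$ vectors in total. So with probability $1-o(1)$, inequality (2) holds for all $v$. With probability $1-o(1)$, every row of $A$ also has weight at most $200\ell$. Fix a matrix with both properties. By (2), it has full row rank.

Let $f(X)=F_t(AX)$. A valid tuple involves at most $w\ell$ bits of $AX$. Hence $f$ is a DNF of width at most $200w\ell^2=O(\log^5N)$.

Suppose that $P$ approximates $f$ and has degree $D<20\ell M$. Averaging $P$ over $\{X:AX=Y\}$ gives an approximation of $F_t(Y)$. A Fourier character of $X$ averages to zero unless its index is $vA$ for some $v$. In that case it becomes the character of $Y$ with index $v$. By (2), the average has degree at most $D/(20\ell)$. Theorem 2.1 now gives $D=\Omega(\ell M)=\Omega(N)$.

The quantum bound follows from Theorem 1.1. A nondeterministic protocol guesses a term of $f$, and the players exchange their four bits for each of its variables. ∎

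## 3 Near-Quadratic Lower Bounds for Fixed Subgraphs

**Theorem 3.1.** *For every sufficiently large constant $k$, the following hold.*

1. *There is a connected graph $H$ with at most $k$ vertices such that detecting a copy of $H$ requires $n^{2-O(k^{-1/5})}$ quantum rounds, even in networks of diameter at most 3.*
2. *Detecting $K_k$ in an $n$-vertex graph whose edges are split between Alice and Bob requires $n^{2-O(k^{-1/5})}$ qubits.*

We use $\mathrm{TREE}_{t,b}$ with a constant $t$ and with $b=\lceil\kappa/w\rceil$.

**Intuition.** Every vertex is a partial witness, and a large clique glues partial witnesses into a whole one. Only short pieces of the witness are compared across the cut.

**The fixed graph.** We describe Alice's side. Bob's side is a copy of it. The vertices are divided into *classes*. Each class has a *scope*, which is a set of bit positions of $z$, and its vertices are assignments to that scope.

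- For each $q$ there are two *row classes*. The class $A^q$ contains all values of $\mathrm{row}_q$, and $B^q$ contains all values of $\mathrm{col}_q$.
- For each digit $c$ there is a *check class*, with scope $W_1[c],\dots,W_w[c]$. It contains the assignments that satisfy the validity conditions for the coordinates of that digit.
- We partition $z$ into $m=\lceil|z|/b\rceil$ pieces of at most $b$ bits. Each piece has a *gadget class* containing all of its values.
- One more class has an empty scope and a single vertex, the *apex*.

Each class is an independent set. Two vertices in different classes of one side are adjacent if they agree on the intersection of their scopes. The cut joins every gadget vertex to its copy on the other side, and it joins the two apexes.

**Constructing $G_{x,y}$.** Alice deletes the edge between $i\in A^q$ and $j\in B^q$ whenever $x^q[i,j]=0$. Bob does the same with $y$.

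Each side has $h=2wr+r+m+1$ classes. Let $H$ consist of two disjoint copies of $K_h$, joined by a matching of $m+1$ edges.

**Lemma 3.1.** *$G_{x,y}$ contains $H$ if and only if $\mathrm{TREE}_{t,b}(x,y)=1$.*

*Proof.* An $h$-clique on Alice's side has one vertex in each class. These vertices agree pairwise and their scopes cover all positions, so they are the restrictions of a single witness $z$. The check classes make its tuple valid, and the edges between the row classes make it fit $x$. Conversely, every witness that fits $x$ gives such a clique. The same holds for Bob. A common witness therefore gives a copy of $H$.

Now consider any copy of $H$. The cut is a matching, so no triangle crosses it, and each of the two cliques lies on one side. Each clique contains the apex of its side. Since the cliques are disjoint, they lie on opposite sides.

The $m+1$ edges between them are thus cut edges. The apexes supply one, and each pair of corresponding gadget classes supplies at most one. Hence the two witnesses agree on all $m$ pieces, so they are equal. ∎

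**Proof of Theorem 3.1.** For large $\kappa$ we have $r=O(tw)$ and $m=O(tw^2)$. So $h\le Ct4^t$ for an absolute constant $C$. Choose the largest $t$ with $2Ct4^t\le k$. Since $(4/3)^5>4$, we get $\epsilon=O(k^{-1/5})$.

A row class has at most $8K^{1+1/w}$ vertices. A check class has at most $2^{wb}\le2^wK$ vertices, and a gadget class has at most $2K^{1/w}$. For fixed $k$, this gives
$$n=O(K^{1+1/w}),\qquad |E_{cut}|=O(K^{1/w}).$$
Each apex is adjacent to its entire side, so the diameter is at most 3. Lemma 3.1, Corollary 2.1 and Theorem 1.2 give a bound of $\Omega(K^{2-\epsilon-1/w}/\log K)$ rounds. Since $1/w<\epsilon$, this is $\Omega(n^{2-4\epsilon})$, which proves the first part.

For the second part, replace the cut by joining every two vertices on opposite sides that agree on the intersection of their scopes. Give these fixed edges to Alice. A $2h$-clique now exists exactly when some witness fits both inputs. Add $k-2h$ universal vertices. By Corollary 2.1, detecting $K_k$ requires $\Omega(K^{2-\epsilon})=\Omega(n^{2-4\epsilon})$ qubits. ∎

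## 4 Near-Quadratic Lower Bounds for NP-Hard Problems

**Theorem 4.1.** *Each of the following requires $n^2/\log^{O(1)}n$ quantum rounds:*

- *deciding 3-colorability;*
- *computing the size of a maximum independent set, a minimum vertex cover or a minimum dominating set;*
- *deciding whether there is a Hamiltonian path.*

We use $g=\mathrm{TREE}_{t^*,1}$, for which $Q^*(g)=\Omega(K^2)$. Both the length of a witness and the number of pairs $q$ are polylogarithmic in $K$.

**A fixed formula.** Each player has a private copy of $z$. For every $q$, the player also has *selector* variables $a^q_i$ and $b^q_j$, one for each row $i$ and each column $j$ of the $q$-th matrix. A single circuit of size $\tilde O(K)$ checks that

- the tuple in $z$ is valid,
- $a^q_i$ is true exactly when $\mathrm{row}_q(z)=i$, and
- $b^q_j$ is true exactly when $\mathrm{col}_q(z)=j$.

Convert both players' circuits into 3-CNF formulas by adding a variable for each gate. Add $2|z|$ clauses stating that the two copies of $z$ are equal, and assign these clauses to Alice.

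The resulting formula $\phi$ has size $\tilde O(K)$, has a connected incidence graph, and does not depend on $x,y$. By Corollary 2.1, $g(x,y)=1$ if and only if $\phi$ has a satisfying assignment with the following property.

> $(\ast)$ For each player and each $q$, the unique true selectors $a^q_i,b^q_j$ point to an entry 1 in that player's matrix.

In each reduction below, the gadget of a variable or clause is placed on the side of its owner. We describe the input edges for Alice, and Bob's are symmetric.

### 4.1 3-colorability

Each player has a palette triangle with vertices $\mathsf T,\mathsf F,\mathsf N$. Six cut edges join the differently named palette vertices, which forces the two palettes to agree.

We apply the standard reduction to $\phi$ [GJS76]. The two literals of a variable are adjacent to each other and to $\mathsf N$. Each clause has a gadget of constant size, attached to its literals and to the palette. The gadget can be colored exactly when one of its literals has color $\mathsf T$.

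For each selector $b^q_j$, add a path $b^q_j-\hat b^q_j-\tilde b^q_j$ and join both new vertices to $\mathsf F$. If $b^q_j$ has color $\mathsf T$, then $\tilde b^q_j$ must have color $\mathsf T$. Otherwise $\tilde b^q_j$ can take color $\mathsf N$.

Alice adds the edge $\{a^q_i,\tilde b^q_j\}$ whenever $x^q[i,j]=0$. A satisfying assignment extends to a proper coloring exactly when it obeys $(\ast)$. So the graph is 3-colorable if and only if $g(x,y)=1$.

### 4.2 Independent set and vertex cover

Represent each variable by two adjacent literal vertices. Represent each clause by a clique with one vertex per literal, and join that vertex to the negation of its literal. Alice adds $\{a^q_i,b^q_j\}$ whenever $x^q[i,j]=0$.

An independent set contains at most one vertex per variable and one per clause. It can attain this bound exactly when some satisfying assignment obeys $(\ast)$. Vertex cover follows by complementation.

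### 4.3 Dominating set

Here we use the observation of [BCD+19] that a row vertex can be dominated through an input edge. Property $(\ast)$ is expressed by the $\tilde O(K)$ additional clauses
$$\neg b^q_j\ \vee\bigvee_{i:\,x^q[i,j]=1}a^q_i,$$
together with Bob's counterparts. Represent each variable by a triangle on its two literals and a private vertex. Represent each clause, old or new, by one vertex adjacent to its literals.

A dominating set meets every triangle. If its size equals the number of variables, it has exactly one vertex per triangle and nothing else. We may take each such vertex to be a literal. A dominating set of this size therefore exists exactly when all the clauses can be satisfied.

### 4.4 Hamiltonian path

**The fixed graph.** We start from the textbook directed construction [Sip13]. Each variable has a *chain*, which is a path with arcs in both directions. An entry vertex has arcs to both ends of the chain, and both ends have arcs to an exit vertex.

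Each occurrence of the variable in a clause $C$ owns two consecutive chain vertices $\alpha,\beta$. This pair is flanked by *separators*, which are inner chain vertices with no other arcs. The clause is a single vertex, with a *detour* $\alpha\to C\to\beta$. The detour runs from left to right for a positive literal, and from right to left for a negative one.

For every selector $v$, add a *row vertex* $\langle v\rangle$, attached by a detour as if it were the unit clause $\neg v$. For each player and each $q$, add an entry vertex with arcs to all $\langle a^q_i\rangle$, and an exit vertex with arcs from all $\langle b^q_j\rangle$.

Connect all these gadgets in series, Alice's first, by an arc from each exit to the next entry. Any Hamiltonian path starts at the first entry and ends at the last exit.

**Constructing $G_{x,y}$.** Alice adds the arc $\langle a^q_i\rangle\to\langle b^q_j\rangle$ whenever $x^q[i,j]=1$. As in [BCD+19], the row vertices that the detours miss will have to be collected through input arcs.

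**Claim 4.1.** *The graph has a Hamiltonian path if and only if $g(x,y)=1$.*

*Proof.* Take a satisfying assignment that obeys $(\ast)$. Traverse each chain from left to right if its variable is true, and from right to left otherwise. Detours cover all clause vertices and the row vertices of all false selectors. For each player and each $q$, the two remaining row vertices are visited between the corresponding entry and exit.

Conversely, take a Hamiltonian path. Suppose that it uses $\alpha\to C$ but not $C\to\beta$, where $C$ is a clause vertex or a row vertex. Then $\beta$ is entered from its separator and is followed by $\alpha$. The separator next to $\alpha$ now has only one usable neighbor, which is impossible. The reversed argument rules out using $C\to\beta$ without $\alpha\to C$.

Hence detours are taken whole, and each chain is traversed from one end to the other. The directions define an assignment. It satisfies $\phi$, because every clause vertex is visited by a detour.

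Let $a^q_i,b^q_j$ be true selectors of one player. Their row vertices cannot be visited by detours. So $\langle a^q_i\rangle$ follows the entry of gadget $q$, and $\langle b^q_j\rangle$ follows some $\langle a^q_{i'}\rangle$. The latter vertex is not on a detour either, so it also follows that entry. Thus $i'=i$, and $(\ast)$ holds. ∎

To obtain an undirected graph, use the usual replacement of each vertex $v$ by a path $v_{in}-v_{mid}-v_{out}$, and of each arc $u\to v$ by the edge $\{u_{out},v_{in}\}$ [Sip13].

**Proof of Theorem 4.1.** Each of the four constructions is a family of lower bound graphs for $g$, with $n=\tilde O(K)$ vertices. Apart from $O(1)$ edges, the cut comes from the $2|z|$ equality clauses, so it has polylogarithmic size. Theorem 1.2 gives $\tilde\Omega(K^2)=\tilde\Omega(n^2)$ rounds. ∎

## 5 Limitations of Short Witnesses

The number of synchronized entries has to grow for the exponent to approach 2.

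**Claim 5.1.** *If $f$ is a DNF of constant width $d$ on $N$ variables, then $Q^*(f^\wedge)=O(N^{d/(d+1)}\log N)$.*

*Proof.* A quantum walk finds $d$ variables that satisfy a term using $O(N^{d/(d+1)})$ queries [Amb07, CE05]. The players simulate each query with $O(\log N)$ qubits [BCW98]. ∎

For $d=1$ and $N=O(n^2)$, this is the near-linear barrier that the classical constructions meet. Similarly, the $\tilde O(n^{2-2/k})$-query algorithm for $K_k$ [MSS07] gives a protocol with $\tilde O(n^{2-2/k})$ qubits. Together with the classical algorithm of [EFF+19], this shows that the term $k^{-1/5}$ in Theorem 3.1 cannot be replaced by $o(1/k)$.

## 6 Discussion

Quantum messages save at most a polylogarithmic factor for the problems of Theorem 4.1. For fixed patterns, the worst-case exponent still tends to 2.

Two questions remain. The first is to locate the gap between that exponent and 2, which lies between $\Omega(1/k)$ and $O(k^{-1/5})$. The second is whether Theorem 2.2 holds for constant-depth circuits of polynomial size.
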